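\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\oD}{\overline D}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\title{Fourier bases and a covering theorem of Lebesgue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every bounded spectral set in $\R^d$, $d\ge2$, has three non-overlapping translates which meet at a point, and that the boundary points where this happens form a set of positive $(d-2)$-dimensional measure. No convexity, connectedness or regularity is assumed. At every other boundary point, the set and one of its translates tile a neighborhood. We also prove Fuglede's conjecture, in all dimensions $d\ge 2$, for Lipschitz domains in which no patch of the boundary is repeated.
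\end{abstract}

\maketitle

\section*{Introduction and statement of results}

\subsection*{Fourier bases}
Throughout, $d\ge2$ and $D\subset\R^d$ is a bounded measurable set of positive measure. Put $e_\lambda(x)=e^{2\pi i\lambda\cdot x}$. The set $D$ is \emph{spectral}, with \emph{spectrum} $\Lambda$, if $\{e_\lambda\}_{\lambda\in\Lambda}$ is an orthogonal basis of $L^2(D)$. It \emph{tiles} if some collection of its translates covers almost every point of $\R^d$ exactly once.

\begin{conjecture}[Fuglede \cite{Fug}]
The spectral sets are exactly the sets which tile.
\end{conjecture}

This is true for convex bodies \cite{LeMa}. It is false in general \cite{Tao, KoMa}, even for connected sets \cite{GrKo}, and planar counterexamples have been announced in \cite{Zha}. It remains to understand how much of the geometry of a tile is forced by the existence of a spectrum.

The most basic geometric fact about tilings is Lebesgue's covering theorem \cite{Leb}: in a tiling by translates of a bounded set, some point lies in the closures of $d+1$ tiles. In particular, tiles cannot meet only in pairs, so they have edges as well as faces. We prove that all bounded spectral sets have edges, whether or not they tile.

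Closures and boundaries of $D$ are taken in the measure-theoretic sense. Thus $x\in\oD$ if every ball centered at $x$ meets $D$ in positive measure, and $x\in\partial D$ if this holds both for $D$ and for its complement. Two sets \emph{overlap} if their intersection has positive measure. We call three points $x_0,x_1,x_2\in\oD$ a \emph{junction} if no two of the sets
$$D-x_0,\qquad D-x_1,\qquad D-x_2$$
overlap. These three translates then meet at the origin. The points which belong to junctions form a compact subset of $\partial D$, which we call the \emph{edge set} of $D$.

\begin{theorem}
Every bounded spectral set $D$ has a junction. More precisely, let $\Sigma\subset\oD$ be the edge set, or any other compact set containing at least two of the three points of each junction. Then $\Sigma\neq\emptyset$, and if $d\ge3$ the orthogonal projection of $\Sigma$ onto every subspace of dimension $d-2$ has measure at least
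$$\frac{|D|}{4(\diam D)^2}.$$
\end{theorem}

By a \emph{Lipschitz domain} we mean a bounded open set, not necessarily connected, which near each boundary point is the region above the graph of a Lipschitz function in suitable orthonormal coordinates. We write $\cH^s$ for Hausdorff measure.

\begin{corollary}
Let $D$ be a bounded spectral set.
\begin{enumerate}
\item[(a)] The lower density of $D$ is at most $1/3$ at some point of $\partial D$.
\item[(b)] If $D$ is a Lipschitz domain, the closure of the set of boundary points without a tangent hyperplane has positive $\cH^{d-2}$ measure.
\item[(c)] If $D$ is a Lipschitz domain, the graphs describing its boundary cannot all have Lipschitz constant less than $1/\sqrt3$.
\end{enumerate}
\end{corollary}

So the ball fails to be spectral for a topological reason. The same reason excludes all domains with $C^1$ boundary, all sufficiently flat snowflakes, and, for $d\ge3$, all Lipschitz domains with isolated singularities. By \cite{Fug}, if a connected Lipschitz domain violates one of (a)--(c), then the operators $-i\,\partial/\partial x_j$ on $L^2(D)$ have no commuting self-adjoint restrictions.

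\begin{remark}
The regular hexagon shows that the constants in (a) and (c) are sharp in the plane, and the cube shows that the dimension $d-2$ is sharp for every $d$. Boundedness cannot be dropped. If $g$ is an increasing diffeomorphism of $\R$ onto $(0,1)$, then $\{(x,y):g(x)<y<g(x+1)\}$ has smooth boundary, tiles with $\Z^2$, and is therefore spectral. In the plane, Theorem 1 is the exact analogue of Lebesgue's theorem. For $d\ge3$ we do not know whether three translates can be replaced by $d+1$.
\end{remark}

We next describe the faces. Say that $x\in\partial D$ is \emph{matched by} $v$ if $D$ and $D-v$ do not overlap and together cover almost all of a neighborhood of $x$. The unmatched points form a closed set.

\begin{theorem}
Let $D$ be a bounded spectral set. Every point of $\partial D$ outside the edge set is matched. If $D$ is a Lipschitz domain, the set of unmatched points has $\cH^{d-1}$ measure zero.
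\end{theorem}

These local tilings need not fit together, since a piece of the boundary may have several possible partners. Say that $D$ has a \emph{repeated patch} if, for some $w\ne0$, the sets $D$ and $D+w$ agree almost everywhere near some point of $\partial D$. Among Lipschitz domains, this is the only way in which the conjecture can fail.

\begin{theorem}
For a Lipschitz domain $D$ with no repeated patch the following are equivalent: $D$ is spectral; $D$ tiles; $D$ tiles with a lattice. When they hold, the tiling and the spectrum are unique up to translation, and they are dual lattices.
\end{theorem}

The cube is instructive here. Its flat faces repeat under small translations, and it has many spectra. Now bend it by the map
$$x_j\mapsto x_j+\epsilon\prod_{k\ne j}x_k(1-x_k),\qquad 1\le j\le d,$$
with $\epsilon>0$ small. The image of $[0,1]^d$ still tiles with $\Z^d$, but it has no repeated patch, so only the translates of $\Z^d$ survive as spectra.

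The idea of the proof is to treat a spectrum as a tiling by orthogonal projections. Multiplication by the indicator functions of subsets of $D+t$ gives, for each $t$, a resolution of the identity on $\ell^2(\Lambda)$. We let $t$ run over the vertices of a finely triangulated square and carry out the signed count which proves Sperner's lemma. The projections do not commute, but for three translates all the necessary cancellations still take place, and the surviving terms are located near junctions. Landau's density theorem turns this into a lower bound for the size of $\Sigma$.

The disk was shown not to be spectral in \cite{Fug}. Iosevich, Katz and Pedersen \cite{IKP} treated balls in all dimensions by counting distances. After work on convex bodies in \cite{Kol, IKT1, IKT2, GrLe}, Lev and Matolcsi \cite{LeMa} settled the convex case by proving that a bounded spectral set weakly tiles its complement. Uniqueness of the spectrum for certain convex polytopes is proved in \cite{GrLe}. For non-convex polytopes, necessary conditions which balance opposite faces appear in \cite{KoPa, LeLi, KLM}. Recently Wan \cite{Wan} and Ortega-Cerd\`a \cite{Ort} excluded even Riesz bases of exponentials on balls and on several other classes of domains; the obstruction in \cite{Ort} is that the boundary meets its translates in sets of surface measure zero. Weak tiling and this last obstruction compare $D$ with one translate at a time, whereas Theorem 1 concerns three translates at once. The device of comparing the expansions on different translates of $D$ goes back to \cite{Fug}, and is used for Riesz bases in \cite{KNO, Wan}.

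\section*{Orthogonality}

In this section $\Lambda$ is a spectrum for $D$. After a dilation and the removal of a null set we may assume that $|D|=1$ and $D\subset\oD$. The set
$$\Delta=\{v:|D\cap(D+v)|>0\}$$
is open and symmetric, and it contains the origin. We write $\widehat g(\xi)=\int g\,\overline{e_\xi}$ and $\widetilde g(x)=\overline{g(-x)}$.

Since $\widehat\chi_D$ has no zeros near the origin, $\Lambda$ is uniformly separated. By the Plancherel--P\'olya inequality,
\begin{equation}\label{pp}
\sum_{\lambda\in\Lambda}|\widehat g(\lambda)|^p\le C_E\|\widehat g\|_p^p,\qquad p=1,2,
\end{equation}
for $g$ supported in a bounded set $E$. For $g\in L^2$ with bounded support put $Tg=(\widehat g(\lambda))_{\lambda\in\Lambda}\in\ell^2(\Lambda)$. If $E$ is bounded and measurable, let $T_E$ be the restriction of $T$ to $L^2(E)$, and let $P(E)=T_ET_E^*$. Thus
$$\langle P(E)c,c\rangle=\int_E\Big|\sum_{\lambda\in\Lambda}c_\lambda e_\lambda\Big|^2 .$$
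The operators $P(E)$ are positive, additive in $E$, and zero on null sets. We have $P(E)P(F)=0$ if and only if $T_E$ and $T_F$ have orthogonal ranges.

The exponentials $e_\lambda$ form an orthonormal basis on every translate of $D$, so $T_{D+t}$ is unitary. For $E\subset D+t$ it carries multiplication by $\chi_E$ to $P(E)$. Hence, for every $t\in\R^d$,
\begin{equation}\label{res}
P(D+t)=\Id,\qquad P(E)P(F)=P(E\cap F)\quad\text{for }E,F\subset D+t.
\end{equation}

Let $\cA$ be the space of compactly supported continuous functions with integrable Fourier transform. By \eqref{pp} we may define
$$K(k)=\sum_{\lambda\in\Lambda}\widehat k(\lambda),\qquad k\in\cA,$$
and then $\langle Tg,Th\rangle=K(g*\widetilde h)$. Let $S$ be the support of the distribution $K-\delta_0$. Mollification and dominated convergence show that $K(k)=k(0)$ for every $k\in\cA$ whose support misses $S$. Consequently
\begin{equation}\label{loc}
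\langle Tg,Th\rangle=\langle g,h\rangle\qquad\text{if }(\supp g-\supp h)\cap S=\emptyset .
\end{equation}

Part (i) of the next statement is well known; see \cite{Kol}.

\begin{proposition}
Let $E$ and $F$ be bounded measurable sets.
\begin{enumerate}
\item[(i)] $S\cap\Delta=\emptyset$. In particular $\supp K=S\cup\{0\}$.
\item[(ii)] If $E\cap F=\emptyset$ and $P(E)P(F)\ne0$, then $E-F$ is at distance zero from $S$.
\item[(iii)] If $P(E)P(F)=0$, then $|E\cap(F+v)|=0$ for every $v\in S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (ii) follows from \eqref{loc}. For the other two, let
$$a(v)=\chi_E*\widetilde\chi_F(v)=|E\cap(F+v)|.$$
For $k\in\cA$ we have $\widehat{ak}=\widehat k*(\widehat\chi_E\overline{\widehat\chi_F})$. Summing over $\Lambda$, and using \eqref{pp} to justify Fubini's theorem, we get
$$K(ak)=\int\widehat k(\xi)\,\langle T(e_\xi\chi_E),T(e_\xi\chi_F)\rangle\,d\xi .$$
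Since $\widehat a\in L^1$, Wiener's lemma shows that every test function supported in the open set $\{a>0\}$ has the form $ak$ with $k\in\cA$.

If $E=F=D$, the inner product equals $1$. Then $K(ak)=k(0)=(ak)(0)$, so $K=\delta_0$ on $\Delta$. If $P(E)P(F)=0$, the inner product vanishes, so $K=0$ on $\{a>0\}$.
\end{proof}

Call a pair $(x_0,x_1)\in\oD\times\oD$ \emph{free} if there is no $x_2$ for which $x_0,x_1,x_2$ is a junction.

\begin{proposition}
For every compact set $\mathcal C$ of free pairs there is $r>0$ with the following property. Let $(x_0,x_1)\in\mathcal C$ and $t\in\R^d$, and let
$$E\subset B(x_0+t,r),\qquad F\subset B(x_1+t,r)$$
be measurable sets, disjoint from each other and from $D+t$. Then $P(E)P(F)=0$.
\end{proposition}

\begin{proof}
Suppose that the property fails for a given $r$. Cut $D+t$ into finitely many measurable pieces $G$ of diameter less than $r$. By \eqref{res},
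$$0\ne P(E)P(F)=\sum_GP(E)P(G)P(F).$$
So there is a piece $G$ for which $P(E)P(G)$ and $P(G)P(F)$ are both non-zero. Choose $x_2\in G-t$. By Proposition 1(ii), each of the vectors
$$x_0-x_1,\qquad x_0-x_2,\qquad x_2-x_1$$
is within $2r$ of $S$.

If this happens for arbitrarily small $r$, compactness gives $(x_0,x_1)\in\mathcal C$ and $x_2\in\oD$ for which all three vectors belong to $S$. By Proposition 1(i) these points form a junction, a contradiction.
\end{proof}

\section*{Proof of Theorem 1}

The quantitative part of the proof uses Landau's theorem \cite{Lan}; see also \cite{NiOl}.

\begin{theorem}[Landau]
Let $W\subset\R^d$ be bounded and measurable. Suppose that for some $b>0$ and all finite sums,
$$\int_W\Big|\sum_{\lambda\in\Lambda}c_\lambda e_\lambda\Big|^2\ge b\sum_{\lambda\in\Lambda}|c_\lambda|^2 .$$
Then $\limsup_{R\to\infty}\#(\Lambda\cap B(0,R))/|B(0,R)|\le|W|$.
\end{theorem}

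We keep the normalization $|D|=1$. The spectrum $\Lambda$ then has density $1$, as one sees by integrating Parseval's identity $\sum_\lambda|\widehat\chi_D(\lambda-\xi)|^2=1$ over a large ball.

Let $\ell=\diam D$. After a rigid motion, the projection in question is $\pi(y)=(y_3,\dots,y_d)$, and $\oD\subset[0,\ell]^2\times\R^{d-2}$. Put $Q=[-\ell,0]^2\times\{0\}$. Fix $\delta>0$, let $\Sigma_\delta$ be the open $\delta$-neighborhood of $\Sigma$, and put
$$W=\Sigma_\delta+Q,\qquad X=\oD\setminus\Sigma_\delta .$$
For the moment we allow $\Sigma=\emptyset$, in which case $W=\emptyset$. No junction has two points in $X$, so $X\times X$ is a compact set of free pairs. Let $r$ be the corresponding number in Proposition 2. Triangulate $Q$ into finitely many triangles, say $n$, of diameter less than $r/2$.

\subsection*{The signed count}
Let $H=\{y:y_1>0\}$ and $H'=\{y:y_2>0\}$. For $s,t\in Q$ define
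$$\phi_t=P(H\cap(D+t)),\qquad\psi_t=P(H'\cap(D+t)),\qquad\omega(s,t)=\phi_s\psi_t-\phi_t\psi_s .$$
For a triangle $\sigma$ with vertices $p_0,p_1,p_2$ in counterclockwise order, put
$$A_\sigma=\omega(p_0,p_1)+\omega(p_1,p_2)+\omega(p_2,p_0).$$
As $\omega(t,s)=-\omega(s,t)$, the interior edges cancel in $\sum_\sigma A_\sigma$. What is left is the sum of $\omega$ around the boundary of $Q$.

On the left side of $Q$ we have $\phi=0$, and on the bottom $\psi=0$, so these sides contribute nothing. On the right side $\phi=\Id$, so $\omega(s,t)=\psi_t-\psi_s$, which telescopes to $\Id$. On the top $\psi=\Id$, so $\omega(s,t)=\phi_s-\phi_t$. The top is traversed from right to left, and this also telescopes to $\Id$. Therefore
\begin{equation}\label{sperner}
\sum_\sigma A_\sigma=2\,\Id .
\end{equation}

\subsection*{One triangle}
Fix $\sigma$. We have $A_\sigma=\sum_{i,j}\epsilon_{ij}\phi_{p_i}\psi_{p_j}$, where $(\epsilon_{ij})$ is the antisymmetric matrix with $\epsilon_{01}=\epsilon_{12}=\epsilon_{20}=1$. For non-empty $I\subset\{0,1,2\}$, let $D_I$ be the set of points which belong to $D+p_i$ exactly when $i\in I$. By additivity,
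$$A_\sigma=\sum_{I,J}\epsilon(I,J)\,P(H\cap D_I)\,P(H'\cap D_J),\qquad\epsilon(I,J)=\sum_{i\in I,\ j\in J}\epsilon_{ij}.$$
Three kinds of terms vanish.
\begin{itemize}
\item If $I=J$, then $\epsilon(I,J)=0$ by antisymmetry.
\item If $I\ne J$ and $I\cap J\ne\emptyset$, then $D_I$ and $D_J$ are disjoint subsets of a single translate of $D$. The product of operators is zero by \eqref{res}.
\item If $J$ is the complement of $I$, then $\epsilon(I,J)=-\epsilon(I,I)=0$, because the rows of $(\epsilon_{ij})$ have sum zero.
\end{itemize}
Only pairs of distinct singletons remain. Thus
\begin{equation}\label{single}
A_\sigma=\sum_{i\ne j}\epsilon_{ij}P(E_i)P(F_j),\qquad E_i=H\cap D_{\{i\}},\quad F_j=H'\cap D_{\{j\}} .
\end{equation}

We claim that
\begin{equation}\label{away}
P(E_i\setminus W)\,P(F_j\setminus W)=0,\qquad i\ne j.
\end{equation}
By additivity it is enough to show that $P(E)P(F)=0$ for non-empty measurable sets $E\subset E_i\setminus W$ and $F\subset F_j\setminus W$ of diameter less than $r/2$. Choose $x_0\in E-p_i$ and $x_1\in F-p_j$. These points lie in $D$. They are not in $\Sigma_\delta$, since $E$ and $F$ miss $W$. Hence $(x_0,x_1)\in X\times X$. Let $t$ be the third vertex of $\sigma$. Then $E\subset B(x_0+t,r)$ and $F\subset B(x_1+t,r)$, and the sets $E$, $F$ and $D+t$ are pairwise disjoint. Proposition 2 gives \eqref{away}.

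\subsection*{Conclusion}
By \eqref{away},
$$P(E_i)P(F_j)=P(E_i\cap W)P(F_j)+P(E_i\setminus W)P(F_j\cap W).$$
Each factor here is an orthogonal projection, by \eqref{res}. Moreover, $\|P(E_i\cap W)c\|^2$ and $\|P(F_j\cap W)c\|^2$ are at most $\langle P(W)c,c\rangle$. As \eqref{single} has six terms,
$$|\langle A_\sigma c,c\rangle|\le12\,\|c\|\,\langle P(W)c,c\rangle^{1/2},\qquad c\in\ell^2(\Lambda).$$
Summing over $\sigma$ and using \eqref{sperner}, we obtain
$$\int_W\Big|\sum_{\lambda\in\Lambda}c_\lambda e_\lambda\Big|^2\ge\frac{\|c\|^2}{36n^2}.$$
In particular $W$ is non-empty, and so is $\Sigma$. Taking $\Sigma$ to be the edge set, we see that a junction exists.

Theorem 4 now gives $|\Sigma_\delta+Q|\ge1$, whatever the value of $n$. Letting $\delta\to0$ we get $|\Sigma+Q|\ge1$, because $\Sigma+Q$ is compact. Finally,
$$\Sigma+Q\subset[-\ell,\ell]^2\times\pi(\Sigma),$$
so $\pi(\Sigma)$ has measure at least $1/(4\ell^2)$ when $d\ge3$. Theorem 1 is proved. \qed

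\begin{proof}[Proof of the Corollary]
The lower densities of $D$ at the three points of a junction add up to at most $1$. This gives (a).

A Lipschitz domain has positive lower density at every boundary point, and density $1/2$ wherever there is a tangent hyperplane. So at most one point of a junction has a tangent hyperplane, and we may take the set in (b) as $\Sigma$. Since projections do not increase Hausdorff measure, (b) follows.

If (c) failed, each of the three translates at a junction would contain a truncated circular cone with vertex at the origin and half-angle greater than $\pi/3$. These cones do not overlap, so their unit axes would satisfy $u_i\cdot u_j<-1/2$ for $i\ne j$. This gives $|u_0+u_1+u_2|^2<0$, which is absurd.
\end{proof}

\section*{Proof of Theorem 2}

We first construct a version of the weak tiling measure of \cite{LeMa}. We need to know that it is supported in $S$, so we include the argument.

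\begin{proposition}
There is a locally finite positive measure $\nu$, supported in $S$, such that
$$\nu(\oD-x)\ge1\qquad\text{for all }x\in\partial D.$$
If $K=\alpha\delta_v$ near a point $v\in S$, then $\nu(\{v\})=|\alpha|^2$.
\end{proposition}

\begin{proof}
For small $\eta>0$ let
$$g_\eta=|B(0,\eta)|^{-1/2}\chi_{B(0,\eta)},\qquad u_\eta=\sum_{\lambda\in\Lambda}\widehat g_\eta(\lambda)e_\lambda .$$
Since $0\notin S$, \eqref{loc} gives $\|Tg_\eta\|=1$. Hence the functions $u_\eta$ are bounded in $L^2_{\rm loc}$, and $\int_{D-x}|u_\eta|^2=1$ for every $x$. For $h\in L^2$ with bounded support,
\begin{equation}\label{ext}
\langle h,u_\eta\rangle=\langle Th,Tg_\eta\rangle=K(h*\widetilde g_\eta).
\end{equation}
By \eqref{loc}, the function $w_\eta=u_\eta-g_\eta$ is supported within distance $\eta$ of $S$. In particular $|u_\eta|^2=|g_\eta|^2+|w_\eta|^2$ for small $\eta$. Let $\nu$ be a vague limit of the measures $|w_\eta|^2\,dy$ along a sequence $\eta\to0$. It is supported in $S$.

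If $x$ is a density point of the complement of $D$, then $\int_{D-x}|g_\eta|^2\to0$. Since $\oD$ is compact, it follows that $\nu(\oD-x)\ge1$. Such points accumulate at every point of $\partial D$, and $x\mapsto\nu(\oD-x)$ is upper semicontinuous. This proves the first assertion.

If $K=\alpha\delta_v$ near $v$, then \eqref{ext} shows that $u_\eta=\overline\alpha\,g_\eta(\cdot-v)$ on a fixed neighborhood of $v$, for all small $\eta$. This proves the second.
\end{proof}

\begin{proposition}
Let $x\in\partial D$ and $v\in S$, and suppose that $x+v\in\oD$ and that $(x+v,x)$ is free. Then $x$ is matched by $v$, and by every $v'\in S$ sufficiently close to $v$.
\end{proposition}

\begin{proof}
Apply Proposition 2 to this one pair, with $t=0$, and decrease $r$ so that $r<|v|/2$. For
$$E=B(x+v,r)\setminus D,\qquad F=B(x,r)\setminus D$$
we get $P(E)P(F)=0$. Let $v'\in S$ and $|v'-v|<r/2$. By Proposition 1(iii), $|E\cap(F+v')|=0$. Therefore almost every $y\in B(x,r/2)$ satisfies $y\in D$ or $y+v'\in D$. By Proposition 1(i), the sets $D$ and $D-v'$ do not overlap.
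\end{proof}

Let $x\in\partial D$ lie outside the edge set. Proposition 3 provides $v\in S$ with $x+v\in\oD$. The pair $(x+v,x)$ is free, so $x$ is matched by Proposition 4.

Now let $D$ be a Lipschitz domain, and let $Y$ be the Borel set of boundary points at which $D$ does not have density $1/2$. By Rademacher's theorem, $\cH^{d-1}(Y)=0$. Any pair of points of $\oD\setminus Y$ is free, because the density of $D$ is at least $1/2$ at both, and its lower density is positive at any third point of $\oD$. By Fubini's theorem,
$$\int_{\partial D}\nu(Y-x)\,d\cH^{d-1}(x)=\int\cH^{d-1}\big(\partial D\cap(Y-v)\big)\,d\nu(v)=0 .$$
Proposition 4 therefore shows that, for $\cH^{d-1}$-almost every $x\in\partial D$,
\begin{equation}\label{ae}
x\text{ is matched by $\nu$-almost every }v\in\oD-x,\text{ and by all points of $S$ near such a $v$.}
\end{equation}
Since $\nu(\oD-x)\ge1$, each such $x$ is matched. Theorem 2 is proved. \qed

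\section*{Proof of Theorem 3}

Let $D$ be a Lipschitz domain with no repeated patch. A point $x\in\partial D$ is matched by at most one vector. Indeed, if it is matched by $v$ and by $v'$, then $D$ and $D+v-v'$ agree almost everywhere near the boundary point $x+v$. Both directions of the theorem will be reduced to the following statement.

\begin{proposition}
Let $\Gamma$ be a subgroup of $\R^d$ such that no two of the sets $D+\gamma$, $\gamma\in\Gamma$, overlap. Suppose that $\cH^{d-1}$-almost every point of $\partial D$ is matched by an element of $\Gamma$. Then $\Gamma$ is a lattice, and $D$ tiles with $\Gamma$.
\end{proposition}

\begin{proof}
The group $\Gamma$ is discrete, since $\Gamma\cap\Delta=\{0\}$. The set $N$ of boundary points not matched by any element of $\Gamma$ is compact. Hence $N+\Gamma$ is a closed set of $\cH^{d-1}$ measure zero. Its complement $O$ is therefore open, connected and of full measure.

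Let $y\in O$. If $y\notin\oD+\Gamma$, then $D+\Gamma$ misses a neighborhood of $y$. Otherwise, for some $\gamma\in\Gamma$, the point $y-\gamma$ is either interior to $D$ or matched by an element of $\Gamma$. In that case $D+\Gamma$ covers almost all of a neighborhood of $y$. So the indicator function of $D+\Gamma$ agrees almost everywhere with a locally constant function on $O$, which must equal $1$. Since $D$ is bounded, $\Gamma$ has full rank.
\end{proof}

Suppose first that $D$ has a spectrum $\Lambda$. We may assume that $|D|=1$ and $0\in\Lambda$. Put
$$\Gamma=\{v\in\R^d:\lambda\cdot v\in\Z\text{ for all }\lambda\in\Lambda\}.$$
The distribution $K$ is invariant under $\Gamma$, so $\Gamma\subset\supp K=S\cup\{0\}$. By Proposition 1(i), the translates of $D$ by $\Gamma$ do not overlap.

Let $x$ satisfy \eqref{ae}, and let $v$ be the unique vector which matches it. By \eqref{ae} and Proposition 3, $\nu(\{v\})\ge1$ and $v$ is an isolated point of $S$. Near $v$, then, $K$ is a finite linear combination of derivatives of $\delta_v$. Take a test function $k$, supported close to $v$ and equal to $1$ near $v$. The polynomial $\xi\mapsto\overline{e_\xi(v)}\,K(e_\xi k)$ is bounded, by \eqref{pp}, and so is constant. Thus $K=\alpha\delta_v$ near $v$, and Proposition 3 gives $|\alpha|\ge1$.

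For $g\in L^2$ supported in a sufficiently small ball, put $g_v=g(\cdot-v)$. Then
$$\|Tg_v\|=\|Tg\|=\|g\|,\qquad\langle Tg_v,Tg\rangle=K(g_v*\widetilde g)=\alpha\|g\|^2 .$$
So equality holds in the Cauchy--Schwarz inequality, and $Tg_v=\alpha Tg$. This says that
$$e^{-2\pi i\lambda\cdot v}\,\widehat g(\lambda)=\alpha\,\widehat g(\lambda),\qquad\lambda\in\Lambda .$$
For each $\lambda$ we can choose $g$ with $\widehat g(\lambda)\ne0$. Since $0\in\Lambda$, we conclude that $\alpha=1$ and $v\in\Gamma$.

By Proposition 5, $D$ tiles with the lattice $\Gamma$. The dual lattice $\Gamma^*$ is then a spectrum for $D$, by the theory of Fourier series on $\R^d/\Gamma$. It contains $\Lambda$, and so $\Lambda=\Gamma^*$.

Suppose next that the translates $D+t$, $t\in\Theta$, tile. The set $\Theta$ is uniformly separated. Put $\Gamma=\{v:\Theta+v=\Theta\}$. Again the translates of $D$ by $\Gamma$ do not overlap. With $Y$ as in the previous section, $Y+\Theta-\Theta$ has $\cH^{d-1}$ measure zero. Let $x\in\partial D$ lie outside this set, and let $t\in\Theta$.

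The point $x+t$ belongs to the closures of at least two tiles, and each tile whose closure contains it has density at least $1/2$ there. So there are exactly two such tiles, $D+t$ and $D+t'$, and $x$ is matched by $v=t-t'$. By uniqueness, $v$ does not depend on $t$. Hence $\Theta-v\subset\Theta$. As both sets give tilings, they are equal, and $v\in\Gamma$. By Proposition 5, $D$ tiles with the lattice $\Gamma$, so $\Theta$ is a single coset of $\Gamma$. As before, $\Gamma^*$ is a spectrum for $D$.

It remains to prove uniqueness. We have shown that every tiling set is a translate of a tiling lattice, and that every spectrum is a translate of the dual of one. Let $\Gamma_1$ and $\Gamma_2$ be two tiling lattices. By the preceding paragraph, almost every boundary point is matched by an element of $\Gamma_1$ and by an element of $\Gamma_2$, and these elements must coincide. Proposition 5 shows that $D$ tiles with $\Gamma_1\cap\Gamma_2$, whence $\Gamma_1=\Gamma_2$. Theorem 3 is proved. \qed

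\begin{thebibliography}{KoMa}

\bibitem[Fug]{Fug} B. Fuglede, \emph{Commuting self-adjoint partial differential operators and a group theoretic problem}, J. Funct. Anal. \textbf{16} (1974), 101--121.

\bibitem[GrKo]{GrKo} R. Greenfeld and M. Kolountzakis, \emph{Tiling, spectrality and aperiodicity of connected sets}, arXiv:2305.14028.

\bibitem[GrLe]{GrLe} R. Greenfeld and N. Lev, \emph{Fuglede's spectral set conjecture for convex polytopes}, Anal. PDE \textbf{10} (2017), 1497--1538.

\bibitem[IKP]{IKP} A. Iosevich, N. Katz, and S. Pedersen, \emph{Fourier bases and a distance problem of Erd\H os}, Math. Res. Lett. \textbf{6} (1999), 251--255.

\bibitem[IKT1]{IKT1} A. Iosevich, N. Katz, and T. Tao, \emph{Convex bodies with a point of curvature do not have Fourier bases}, Amer. J. Math. \textbf{123} (2001), 115--120.

\bibitem[IKT2]{IKT2} A. Iosevich, N. Katz, and T. Tao, \emph{The Fuglede spectral conjecture holds for convex planar domains}, Math. Res. Lett. \textbf{10} (2003), 559--569.

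\bibitem[Kol]{Kol} M. Kolountzakis, \emph{Non-symmetric convex domains have no basis of exponentials}, Illinois J. Math. \textbf{44} (2000), 542--550.

\bibitem[KLM]{KLM} M. Kolountzakis, N. Lev, and M. Matolcsi, \emph{Spectral sets and weak tiling}, arXiv:2209.04540.

\bibitem[KoMa]{KoMa} M. Kolountzakis and M. Matolcsi, \emph{Tiles with no spectra}, Forum Math. \textbf{18} (2006), 519--528.

\bibitem[KoPa]{KoPa} M. Kolountzakis and M. Papadimitrakis, \emph{A class of non-convex polytopes that admit no orthonormal basis of exponentials}, Illinois J. Math. \textbf{46} (2002), 1227--1232.

\bibitem[KNO]{KNO} G. Kozma, S. Nitzan, and A. Olevskii, \emph{A set with no Riesz basis of exponentials}, Rev. Mat. Iberoam. \textbf{39} (2023).

\bibitem[Lan]{Lan} H. Landau, \emph{Necessary density conditions for sampling and interpolation of certain entire functions}, Acta Math. \textbf{117} (1967), 37--52.

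\bibitem[Leb]{Leb} H. Lebesgue, \emph{Sur les correspondances entre les points de deux espaces}, Fund. Math. \textbf{2} (1921), 256--285.

\bibitem[LeLi]{LeLi} N. Lev and B. Liu, \emph{Spectrality of polytopes and equidecomposability by translations}, Int. Math. Res. Not. (2021).

\bibitem[LeMa]{LeMa} N. Lev and M. Matolcsi, \emph{The Fuglede conjecture for convex domains is true in all dimensions}, Acta Math. \textbf{228} (2022), 385--420.

\bibitem[NiOl]{NiOl} S. Nitzan and A. Olevskii, \emph{Revisiting Landau's density theorems for Paley--Wiener spaces}, C. R. Math. Acad. Sci. Paris \textbf{350} (2012), 509--512.

\bibitem[Ort]{Ort} J. Ortega-Cerd\`a, \emph{There are no Riesz bases of exponentials in balls and triangles}, arXiv:2609.18426.

\bibitem[Tao]{Tao} T. Tao, \emph{Fuglede's conjecture is false in 5 and higher dimensions}, Math. Res. Lett. \textbf{11} (2004), 251--258.

\bibitem[Wan]{Wan} Z. Wan, \emph{Sets with no Riesz bases of exponentials}, arXiv:2609.16674.

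\bibitem[Zha]{Zha} T. Zhang, \emph{Both directions of Fuglede's conjecture fail in dimension two}, arXiv:2607.15632.

\end{thebibliography}

\end{document}
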